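\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\asym}{\operatorname{asym}}
\newcommand{\Bel}{\operatorname{Bel}}

\begin{document}
\title{Boltzmann planar maps: a metric path to Liouville quantum gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
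We prove that bipartite Boltzmann planar maps, with any regular critical face weights, converge to the $\sqrt{8/3}$-Liouville quantum gravity sphere under circle packing and under Riemann uniformization. The area measure and the metric converge jointly. The limit depends neither on the weights nor on the way the faces are triangulated. Conformal convergence was previously known for a few individual models. Our proof uses no mating-of-trees bijection. It deduces the conformal limit from the metric limit, the spatial Markov property, and the invariance of the model under reflecting an explored region.
\end{abstract}

\section{Introduction}\label{sec:intro}
We study the conformal structure of large random planar maps with arbitrary face degrees. A central prediction of two-dimensional quantum gravity is that such a map, once embedded conformally, is close to a \emph{Liouville quantum gravity} (LQG) surface of parameter $\sqrt{8/3}$, whatever the microscopic weights. See \cite{DS,DKRV} for mathematical formulations. Universality is known for the map seen as an abstract metric space \cite{LG13,Mar}. In this paper we prove it for the conformal structure, for all regular critical bipartite Boltzmann maps.

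Our starting point is the work of Bernardi, Holden and Sun \cite{BHS}. They related percolated triangulations to LQG through a bijection with Kreweras walks, and this led to the convergence of triangulations under the Cardy embedding \cite{HS}. We know of no such encoding for general face weights. We show that none is needed.

\subsection{Boltzmann maps and their conformal embeddings}
Let $\mathbf q=(q_k)_{k\ge1}$ be non-negative weights, with $q_k>0$ for some $k\ge2$. The weight of a rooted bipartite planar map is $\prod_f q_{\deg(f)/2}$, the product being over its faces. The sequence $\mathbf q$ is \emph{regular critical} if, for some $Z>1$,
\[
\xi(0)=Z^{-1},\qquad \xi(k)=Z^{k-1}\binom{2k-1}{k}q_k\quad(k\ge1)
\]
is a probability distribution with mean one and a finite exponential moment. Let $M_n$ be a map with $n$ vertices, sampled proportionally to its weight. Throughout, $n$ is restricted to the \emph{admissible} integers, for which this makes sense. Replacing $q_k$ by $t^{k-1}q_k$ does not change the law of $M_n$, and a suitable $t$ makes any finitely supported sequence with $q_1=0$ regular critical. So all these sequences are covered, in particular uniform $2p$-angulations.

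A \emph{filling rule} turns $M_n$ into a triangulation $T_n$. Every edge is subdivided into the same fixed number of edges. The faces are then triangulated independently, possibly with new inner vertices. The law used for a face depends only on its degree and is invariant under the rotations and reflections of the face. No other assumption is made on it. For example, one may join the corners of each face to a new central vertex, or take an iterated barycentric subdivision.

Sample three independent uniform vertices $v_1,v_2,v_3$ of $M_n$. We consider two embeddings $z_n$ into $\Sp=\C\cup\{\infty\}$.
\begin{itemize}
\item \emph{Riemann uniformization.} Make each face of $T_n$ a unit equilateral triangle. Let $z_n$ be the conformal map from this surface to $\Sp$ that sends $v_1,v_2,v_3$ to $0,1,\infty$.
\item \emph{Circle packing.} Assume that $T_n$ is simple, as the second barycentric subdivision always is. Take its circle packing in $\Sp$, normalized by sending a uniform tangency point on each of the circles of $v_1,v_2,v_3$ to $0,1,\infty$. Let $z_n(v)$ be any point of the disk of $v$.
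\end{itemize}
On the event of vanishing probability that the three points are not distinct, the normalization is arbitrary.

\subsection{The $\sqrt{8/3}$-LQG sphere}
The unit area $\sqrt{8/3}$-LQG sphere \cite{DMS,DKRV} is described by a variant $h$ of the Gaussian free field on $\Sp$. It carries a probability measure $\mu$, formally $e^{\sqrt{8/3}\,h}d^2z$, and a metric $D$. We use the embedding in which three independent samples from $\mu$ lie at $0,1,\infty$. Miller and Sheffield \cite{MS} proved that $(\Sp,D,\mu)$, as a metric measure space, is the Brownian sphere.

\subsection{Scaling limit of the embedded map}
\begin{theorem}\label{thm:main}
Let $\mathbf q$ be regular critical, fix a filling rule, and let $z_n$ be either of the two embeddings. There are a constant $c_{\mathbf q}>0$ and couplings of $M_n$ with the LQG sphere such that the following hold in probability as $n\to\infty$.
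\begin{itemize}
\item[(i)] The measure $n^{-1}\sum_{v\in V(M_n)}\delta_{z_n(v)}$ converges weakly to $\mu$.
\item[(ii)] With $d_{M_n}$ the graph distance,
\[
\max_{u,v\in V(M_n)}\big|c_{\mathbf q}n^{-1/4}d_{M_n}(u,v)-D(z_n(u),z_n(v))\big|\to0 .
\]
\item[(iii)] The largest spherical diameter of an embedded triangle, respectively of a circle, tends to $0$.
\end{itemize}
\end{theorem}

Let us compare this with earlier work. Convergence to the Brownian sphere is due to Le Gall \cite{LG13} and Miermont \cite{Mie}, and for Boltzmann maps to Le Gall \cite{LG13} and Marzouk \cite{Mar}. It does not by itself control any embedding. Convergence to LQG under an embedding was proved for mated-CRT maps by Gwynne, Miller and Sheffield \cite{GMSa}, and for uniform triangulations under the Cardy embedding by Holden and Sun \cite{HS}. In 2026, Holden \cite{Hol} and Holden and Yu \cite{HY} treated tree-weighted maps under the Tutte embedding, circle packing and uniformization. Circle packings of uniform simple triangulations are the subject of \cite{HWWM}. The preprint \cite{OAI} proves convergence of Fortuin--Kasteleyn maps under uniformization. At cluster weight one it gives the case of Theorem~\ref{thm:main} in which $M_n$ is a quadrangulation, each face gets a central vertex, and the embedding is the uniformization. Each of these results concerns a particular model, and none allows general face weights.

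\subsection{Future directions}
Theorem~\ref{thm:main} gives no rate of convergence. We do not treat the Tutte and Cardy embeddings, non-bipartite maps, or weights for which $\xi$ has only a finite variance. The model enters the proof only through Section~\ref{sec:peel} and Theorem~\ref{thm:GHP}, so it is natural to try the same argument on other maps with a Brownian limit and a spatial Markov property.

\subsection{Global strategy of the paper}
Section~\ref{sec:peel} contains the discrete inputs and Section~\ref{sec:lqg} the continuum ones. Section~\ref{sec:conv} reduces Theorem~\ref{thm:main} to a few propositions, which are proved in Section~\ref{sec:proofs}.

The metric convergence places $M_n$ on an LQG sphere. Suppose that the discrete conformal structure degenerates, or converges to a structure other than that of the sphere. In both cases we find a point near which the map has a preferred direction at all small scales. We exclude such a point in two steps.

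First, there is no open set with an exactly constant preferred direction. Such a direction would determine the embedding locally, up to similarity. We cut out a metric ball and glue in its mirror image, which preserves the law of the map. Comparing the two embeddings shows that small filled LQG balls would have an axis of symmetry, and this is false.

Second, by compactness an approximately constant direction is unlikely at any given scale. The peeling process provides independent rings around each point, and a union bound then handles all points at once.

Covering a surface by good annuli is a familiar device in the study of LQG metrics \cite{GMa,GMb} and of quasiconformal maps \cite{HK}. Curien \cite{Cur15} proposed using peeling to study the conformal structure.

\section{Peeling by distances}\label{sec:peel}
\subsection{Basic facts about lazy peeling}
We use the lazy peeling process of \cite{Bud,Cur23}. Open the root edge into a face of degree two. At each time the explored map $\mathfrak e$ has one hole, bounded by a simple cycle of length $2p$, and has $m$ vertices off this cycle. We call the cycle the \emph{boundary}, $p$ the \emph{half-perimeter} and $m$ the \emph{volume}. The whole map is obtained by gluing an \emph{unexplored map} into the hole.

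A step selects a boundary edge. It either reveals the face behind this edge or identifies the edge with another boundary edge. In the second case the hole splits, and the part that does not contain the target is filled in. Faces are revealed together with their triangulations. We write $\PP_n$ for the exploration of $M_n$ with target $v_3$, and $\PP_\infty$ for that of the infinite Boltzmann map with target at infinity. The following facts are from \cite{Bud}; see also \cite{Cur23}.
\begin{itemize}
\item[(P1)] Under $\PP_\infty$, an outcome $\mathfrak e$ has probability $w(\mathfrak e)\,p\binom{2p}{p}Z^{p-1}/2$. Here $w(\mathfrak e)$ is the product of the face weights and of the probabilities of the random choices made. Given $\mathfrak e$, the law of the unexplored map depends only on $p$.
\item[(P2)] Under $\PP_\infty$, the law of the process $(p_t,m_t)$ does not depend on the peeling algorithm. The half-perimeter is the Doob transform of an aperiodic random walk by the function $p\,4^{-p}\binom{2p}{p}$. This walk rescales to a $3/2$-stable process without positive jumps, and its upward steps have exponential tails. As $\ell\to\infty$, the pair $(\ell^{-1}p_{\lfloor\ell^{3/2}t\rfloor},\ell^{-2}m_{\lfloor\ell^{3/2}t\rfloor})_{t\ge0}$ converges in law. The limit consists of the stable process conditioned to stay positive and an increasing process that jumps whenever the first one does.
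\end{itemize}

The total weight of maps with boundary length $2p$, with $n$ vertices and with a marked vertex is
\[
\binom{2p}{p}Z^p\,\frac{p}{n-1}\,\PP(S_{n-1}=-p),
\]
where $S$ is a centered random walk with finite variance and steps at least $-1$. Indeed, the bijections of \cite{BDG,JS} express this weight as $\binom{2p}{p}Z^p$ times the probability that $p$ independent Galton--Watson trees with offspring law $\xi$ have $n-1$ leaves in total. One then applies the cycle lemma to the {\L}ukasiewicz path observed at the leaves. So on outcomes $\mathfrak e$ in which the target has not been swallowed,
\begin{equation}\label{eq:RN}
\frac{\PP_n(\mathfrak e)}{\PP_\infty(\mathfrak e)}=\frac{n-1}{n-1-m}\cdot\frac{\PP(S_{n-1-m}=-p)}{\PP(S_{n-1}=-1)} .
\end{equation}
Euler's formula shows that $-p$ is in the correct congruence class for $S_{n-1-m}$. By the local limit theorem, the ratio \eqref{eq:RN} is bounded when $m\le n/2$. It is close to $1$ when $n$ is large and $m/n$ and $p/\sqrt n$ are small.

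We write $F$ for the largest face degree. By the exponential tails, $F=O(\log n)$ with high probability. This holds both in $M_n$ and for the faces revealed by $O(n)$ peeling steps under $\PP_\infty$.

\subsection{Approaches and rings}
A \emph{phase} is a stretch of exploration run as follows. Let $\partial_0$ be the boundary at its start. Label each vertex of the current boundary by its distance to $\partial_0$ in the explored map, and call the least label the \emph{depth}. Peel a uniform boundary edge among those incident to a vertex of least label. This rule commutes with reflections and uses only what is revealed during the phase. A path from $\partial_0$ to the unexplored map must meet the current boundary. Hence the depth is non-decreasing, and at depth $\lambda$,
\begin{equation}\label{eq:depth}
\begin{gathered}
\text{every vertex of the unexplored map is at distance at least $\lambda$ from $\partial_0$,}\\
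\text{every vertex that has been on the boundary in this phase is within $\lambda+F$ of $\partial_0$.}
\end{gathered}
\end{equation}

Given constants $B,\beta>0$, we use two kinds of phase.
\begin{itemize}
\item An \emph{$\ell$-approach} stops when the half-perimeter equals $\ell$, or when it exceeds $2\ell$, or when the depth reaches $B\sqrt\ell$. It \emph{succeeds} in the first case.
\item An \emph{$\ell$-ring} starts from half-perimeter $\ell$. It stops when the depth reaches $\beta\sqrt\ell$ or when the half-perimeter exceeds $2\ell$. It is \emph{complete} in the first case.
\end{itemize}
We also use the word ring for the piece of map revealed during that phase. Let $N(\ell)$ be the least admissible integer above $\Lambda\ell^2$, where $\Lambda$ is a third constant.

\begin{lemma}\label{lem:hit}
For $\delta>0$, the $\PP_\infty$-probability that the half-perimeter takes the value $\ell$ before exceeding $(1+\delta)\ell$ tends to $1$ as $\ell\to\infty$.
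\end{lemma}
\begin{proof}
By (P2), the first passage above $\ell$ takes $O(\ell^{3/2})$ steps, and the upward steps have uniformly exponential tails. So with high probability the overshoot $j$ is at most $\log^2\ell$. During the next $\ell$ steps the untransformed walk $X$ moves by $o(\ell)$, so the density of the Doob transform tends to $1$. The probability that $X$, started at $j$, visits $0$ within $\ell$ steps is at least
\[
\sum_{t\le\ell}\PP_j(X_t=0)\Big/\sum_{t\le\ell}\PP_0(X_t=0).
\]
This tends to $1$ by the local limit theorem.
\end{proof}

\begin{lemma}\label{lem:phases}
Let $\eps>0$. If $\Lambda$ and $B$ are large enough and $\beta$ is small enough, the following hold for all large $\ell$.
\begin{itemize}
\item[(a)] Stop any peeling exploration when the half-perimeter exceeds $2\ell$. Its laws under $\PP_{N(\ell)}$ and $\PP_\infty$ are within $\eps$ in total variation. With probability at least $1-\eps$ its volume is at most $N(\ell)/2$.
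\item[(b)] Under $\PP_\infty$, an $\ell$-approach started from any half-perimeter $p\le3\ell/4$ succeeds with probability at least $1-\eps$.
\item[(c)] Under $\PP_\infty$, an $\ell$-ring is complete with probability at least $1-\eps$.
\end{itemize}
\end{lemma}
\begin{proof}
By (P2), $m/\ell^2$ and $p/\ell$ are tight at the stopping time in (a). So (a) follows from \eqref{eq:RN}.

For (b), there is $c_0>0$ such that, for large $\ell$ and all $p\le3\ell/4$, the exploration from the root visits $p$ before $[\ell,\infty)$ with probability at least $c_0$. This follows from Lemma~\ref{lem:hit} for large $p$, and from irreducibility for bounded $p$. Start an $\ell$-approach at that visit. If it fails, then either the half-perimeter exceeds $2\ell$ before visiting $\ell$, or the depth reaches $B\sqrt\ell$. The first event has vanishing probability. By (a), applied with $\eps c_0/3$, the second has probability at most
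\[
\eps c_0/3+\PP\big(\diam M_{N(\ell)}\ge B\sqrt\ell\big).
\]
The diameter of $M_N$ is of order $N^{1/4}$ by Theorem~\ref{thm:GHP} below. Taking $B$ large and dividing by $c_0$ gives (b).

Part (c) is proved in Section~\ref{sec:thin}.
\end{proof}

It matters in (c) that the ratio $2$ between the two half-perimeters does not depend on $\eps$.

\section{The Brownian sphere and its conformal structure}\label{sec:lqg}
The next theorem combines \cite[Theorem 9.1]{LG13}, its version with measures \cite{Mar}, and the identification in \cite{MS}. The statement about edges comes from the same proofs, where edges are indexed by the time of the coding process.

\begin{theorem}\label{thm:GHP}
There are couplings of $(M_n,v_1,v_2,v_3)$ with the LQG sphere, and maps $\pi_n:V(M_n)\to\Sp$, such that the following hold in probability. We have
\[
\max_{u,v}\big|c_{\mathbf q}n^{-1/4}d_{M_n}(u,v)-D(\pi_nu,\pi_nv)\big|\to0 .
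\]
The points $\pi_n(v_i)$ tend to $0,1,\infty$. The images under $\pi_n$ of the uniform measure on vertices, and of the law of the origin of a uniform oriented edge, both tend to $\mu$.
\end{theorem}

We fix such couplings. We may take the root edge to be uniform given everything else. Its image then converges to a point $x$ whose conditional law is $\mu$. By tossing a coin, we may also assume that the coupling is invariant under replacing $T_n$ by its mirror image.

Almost surely, $D$ is a geodesic metric that induces the topology of $\Sp$. The H\"older continuity of the coding process gives
\begin{equation}\label{eq:mass}
\mu(B_D(z,r))\ge r^{9/2}\qquad\text{for all $z$ and all small $r$;}
\end{equation}
see \cite{LG10}. Moreover $\mu\{D(x,\cdot)=r\}=0$ for all $r$, because the distance profile has a density \cite{BJ}. The metric is locally determined by $h$, and adding a continuous function $f$ to $h$ multiplies its length element by $e^{f/\sqrt6}$ \cite{GMb}.

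For $y,y'\in\Sp$, let $\lambda(y,y')$ be the supremum, over curves from $y$ to $y'$, of the minimum of $D(x,\cdot)$ on the curve. This function is continuous.

\begin{lemma}\label{lem:cactus}
Almost surely there are no points $y_1,y_2,y_3$ for which the three numbers $\lambda(y_i,y_j)$, $i\ne j$, are equal and smaller than $\min_iD(x,y_i)$.
\end{lemma}
\begin{proof}
Build the Brownian sphere from a Brownian tree with Brownian labels. By re-rooting invariance we may take $x$ to be the point of least label, so that $D(x,\cdot)$ is the label up to a shift. By the cactus bound \cite[Proposition 3.1]{LG10}, $\lambda$ is the minimum of this function on the corresponding segment of the tree. The condition in the lemma persists when the $y_i$ are moved slightly. So we may assume that they are coded by rational times. They then span a tripod, and two of its legs must have the same least label. This has probability zero, since the labels on the legs are independent Brownian motions.
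\end{proof}

\begin{lemma}\label{lem:rigid}
Consider two LQG spheres, coupled in any way. Almost surely, the following holds for any homeomorphism $g$ between domains of the two spheres. If $g$ locally multiplies distances by a constant and masses by a constant, then $g$ is conformal or anticonformal.
\end{lemma}
\begin{proof}
Take the Voronoi tessellation for $D$ of a Poisson process of intensity $t\mu$. Gwynne, Miller and Sheffield \cite{GMSb} proved that, as $t\to\infty$, the quenched law of simple random walk on the cells converges in probability to the law of Brownian motion modulo time change, uniformly in the starting point. Along a subsequence this holds conditionally on almost every surface.

Couple the Poisson processes on the two domains through $g$. For large $t$ the tessellations agree on any fixed compact subset. So $g$ maps Brownian motion, stopped on leaving a small disk, to a time-changed Brownian motion. Hence $u\circ g$ is harmonic whenever $u$ is. In local coordinates $g$ and $g^2$ are harmonic, so $\partial g\cdot\bar\partial g=0$.
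\end{proof}

We shall only use Lemma~\ref{lem:rigid} with deterministic scaling constants.

The \emph{filled ball} $H_r$ is the complement of the component of $\{D(x,\cdot)>r\}$ that contains $\infty$. For a compact set $H\subset\C$, let $\asym(H)$ be the least Hausdorff distance between $H$ and its reflection in a line, divided by $\diam H$.

\begin{lemma}\label{lem:chiral}
There is $\alpha>0$ such that, almost surely, the set $\{t>0:\asym(H_{e^{-t}})\ge\alpha\}$ has positive lower density.
\end{lemma}
\begin{proof}
Near $x$, and up to a similarity and an additive constant, the field is absolutely continuous with respect to that of a $\sqrt{8/3}$-quantum cone near its origin \cite{DMS}. So it suffices to treat the cone. We use the circle average embedding. In the unit disk the field is then a whole-plane free field minus $\sqrt{8/3}\log|\cdot|$. The cone is scale invariant, so $t\mapsto\asym(H_{e^{-t}})$ is stationary. The germ $\sigma$-field at the origin is trivial. By the ergodic theorem, the density equals $\PP(\asym(H_1)\ge\alpha)$.

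To see that this is positive, take a small scalene triangle $\Delta$ around $0$, and let $\Delta^\delta$ be its $\delta$-neighborhood. Let $R$ be the $D$-diameter of $\Delta$ for paths that stay in $\Delta^{\delta/4}$. Let $f\ge0$ be smooth, supported in $\Delta^\delta\setminus\Delta^{\delta/3}$, and equal to $1$ on a band surrounding $\Delta$. For large $s$, the filled balls of $h+sf$ satisfy $\Delta\subset H_r\subset\Delta^\delta$ for all $r\in(R,2R)$. If $\delta$ and $\alpha$ are small, this forces $\asym(H_r)\ge\alpha$. The Cameron--Martin theorem, Fubini's theorem and stationarity finish the proof.
\end{proof}

\section{Convergence of Boltzmann maps to $\sqrt{8/3}$-LQG}\label{sec:conv}
We treat the two embeddings together. Extend $\pi_n$ to the whole surface $T_n$, by sending each point to the image of a vertex of a face of $M_n$ that contains it. The image of a path is then a curve with jumps of size $o(1)$. Conversely, every curve in $\Sp$ is a limit of images of paths of $M_n$. Curves are compared in the uniform distance modulo parametrization.

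\subsection{Moduli and subsequential limits}
For the uniformization, paths are rectifiable curves on $T_n$, and a \emph{metric} $\rho$ is a Borel density, with the usual length and area. For the circle packing, paths are simple paths of $T_n$ and a metric is a function $\rho\ge0$ on the vertices. In this case $\len_\rho(\gamma)=\sum_{v\in\gamma}\rho(v)$ and $\area(\rho)=\sum_v\rho(v)^2$. In both cases, $\Mod(\Gamma)$ is the infimum of $\area(\rho)$ over the metrics that give length at least $1$ to every path of $\Gamma$. It is subadditive in $\Gamma$. We need three further properties.
\begin{itemize}
\item[(M1)] If $0<\Mod(\Gamma)<\infty$, there is a probability measure $\nu$ on $\Gamma$ such that $\int\len_\rho\,d\nu\le(\area(\rho)/\Mod(\Gamma))^{1/2}$ for every $\rho$. In particular $\Mod(\Gamma')\ge\nu(\Gamma')^2\Mod(\Gamma)$ for $\Gamma'\subset\Gamma$.
\item[(M2)] Consider a disk bounded by a simple cycle with four disjoint marked arcs. The moduli of the two families of paths that join opposite arcs inside the disk have product at most $1$.
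\item[(M3)] Suppose two connected subgraphs have embedded images of spherical diameter at least $d$. Then the paths that join them have modulus at least $c(d)>0$. If the images are within distance $d'<d/10$, the modulus is at least $c\log(d/d')$. For the circle packing, this second bound assumes that all circles are smaller than $d'$.
\end{itemize}
For the uniformization, (M1) is the duality theorem of \cite{ADS}, and (M2) and (M3) are classical. For the circle packing, (M1) is the minimax theorem. For (M2), take $\nu$ for one family and use the metric $\rho(v)=\nu\{\gamma\ni v\}$ for the other. For (M3), the disks met by a curve form a connected set in $T_n$. One can join two continua of diameter at least $d$ by a random curve that meets any disk of radius $r$ with probability $O(r/d)$. The squares of these probabilities sum to $O(d^{-2})$, and Cauchy--Schwarz gives the first bound. For the second, use concentric circles with log-uniform radius between $2d'$ and $d/4$.

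For a curve $\gamma$, the \emph{tube} $\Gamma_n(\gamma,\eps)$ is the set of paths whose image under $\pi_n$ is within $\eps$ of $\gamma$. We record the following data:
\begin{itemize}
\item the pair $(D,\mu)$ and the image of the root;
\item the numbers $\Mod(\Gamma_n(\gamma,\eps))\in[0,\infty]$, for rational $\eps$ and a countable dense set of curves $\gamma$;
\item the closure in $\Sp\times\Sp$ of the set of pairs $(\pi_n(y),z_n(y))$. For the circle packing we include every point of the disk of $y$.
\end{itemize}
The laws of these data are tight. A \emph{limit} means a subsequential limit in law, and the set of limit laws is compact. We realize each limit as an almost sure limit by Skorokhod's theorem, keeping the discrete maps on the same probability space. We will add further tight variables, such as indicators of events, by passing to a further subsequence.

\begin{definition}
In a limit, a non-constant curve $\gamma$ is \emph{conducting} if $\Mod(\Gamma_n(\gamma,\eps))\to\infty$ for every $\eps>0$.
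\end{definition}
This property is determined by the limiting data. Subcurves of conducting curves are conducting.

\begin{prop}\label{prop:qc}
There is a constant $K$ such that, in every limit, the set of pairs $(\pi_n,z_n)$ converges almost surely to the graph of a $K$-quasiconformal homeomorphism $\varphi$ of $\Sp$. The map $\varphi$ fixes $0,1,\infty$ and may reverse orientation.
\end{prop}

\subsection{Flat charts and flat points}
For a quasiconformal map $f$, let $\Bel(f)$ be the Beltrami coefficient of whichever of $f$ and $\bar f$ preserves orientation. It is unchanged if $f$ is followed by a conformal or anticonformal map. A \emph{chart} is an injective conformal or anticonformal map from a domain of $\Sp$ to $\C$.

\begin{definition}
Fix $\kappa>0$. A chart $\psi$ is \emph{$\eta$-flat} over an open subset $V$ of its image in either of the following cases.
\begin{itemize}
\item \emph{Type I.} Every horizontal segment in $V$ is within $\eta$ of the image under $\psi$ of a conducting curve.
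\item \emph{Type II.} There is a constant $\zeta$ with $\kappa\le|\zeta|\le1$ such that $\int_V|\Bel(\varphi\circ\psi^{-1})-\zeta|\le\eta$.
\end{itemize}
A chart is \emph{flat} if it is $0$-flat over its whole image. A point $z\in\C$ is \emph{$\delta$-flat} if, for all small $s$, some similarity from $B(z,s)$ onto the unit disk $\DD$ is $\delta$-flat over $\DD$.
\end{definition}

The next two propositions hold for each type and each $\kappa$. Their type II versions presuppose Proposition~\ref{prop:qc}. Only the type I versions are used to prove it.

\begin{prop}\label{prop:chart}
In every limit, almost surely there is no flat chart.
\end{prop}

\begin{prop}\label{prop:point}
There is $\delta>0$ such that, in every limit, almost surely there is no $\delta$-flat point.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider a limit. A Lebesgue point of $\Bel(\varphi)$ at which $|\Bel(\varphi)|\ge\kappa$ is $\delta$-flat of type II for every $\delta$. Applying Proposition~\ref{prop:point} along a sequence $\kappa\to0$ gives $\Bel(\varphi)=0$ almost everywhere. Since $\varphi$ fixes $0,1,\infty$, it is the identity or complex conjugation.

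This holds in every limit. So with high probability $z_n$ is uniformly close to $\pi_n$ or to $\overline{\pi_n}$. Mirroring $T_n$ exchanges the two cases, so the case that occurs is decided by a fair coin independent of $(D,\mu)$. In the second case we replace the LQG sphere by its complex conjugate, which does not change its law. Assertions (i)--(iii) now follow from Theorem~\ref{thm:GHP}.
\end{proof}

\section{Proofs of the scaling limit results}\label{sec:proofs}
\subsection{Rings have positive width}\label{sec:thin}
\begin{proof}[Proof of Lemma~\ref{lem:phases}(c)]
Explore from the root by one phase until the half-perimeter equals $\ell$, and then by a second phase until it exceeds $2\ell$. By (P2), if $u>0$ is small then with high probability the second phase fills two holes with at least $u\ell^2$ vertices each. By part (a) we may work in $M_{N(\ell)}$ with $\Lambda$ large and fixed. The final unexplored map then has at least $N(\ell)/2$ vertices with high probability. Rescale distances as in Theorem~\ref{thm:GHP}. Let $r$ be the depth of the first phase, and put $w=c_{\mathbf q}\beta\Lambda^{-1/4}$.

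By \eqref{eq:depth}, the two holes and the final unexplored map lie at distance at least $r-o(1)$ from the root. Shells of small width have uniformly small mass. So there is $d>0$, independent of $\beta$, such that with high probability these three regions contain points $y_1,y_2,y_3$ at distance at least $r+d$ from the root. These points are connected in the map left unexplored by the first phase, hence by paths that stay at distance at least $r-o(1)$ from the root.

Suppose the ring is not complete. A path between two of the $y_i$ crosses the boundary of one of the holes. By \eqref{eq:depth} it comes within $r+w+o(1)$ of the root. In the limit,
\[
r\le\lambda(y_i,y_j)\le r+w\quad(i\ne j),\qquad D(x,y_i)\ge r+d .
\]
If (c) failed for arbitrarily small $\beta$, such $r,y_1,y_2,y_3$ would exist for every $w>0$ with probability bounded below. By compactness they would exist for $w=0$ with positive probability. This contradicts Lemma~\ref{lem:cactus}.
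\end{proof}

\subsection{Planarity and locality}
Let $c$ be a round circle in $\Sp$. Follow it by a closed walk of $M_n$ and erase the small loops. This gives simple cycles $C_n$ whose images converge to $c$.

For large $n$, the points at a fixed positive distance from $c$ lie on the two sides of $C_n$ according to their side of $c$. Indeed, two such points on the same side of $c$ can be joined without meeting $C_n$. Also, a chord inside $c$ and a chord outside $c$ with interlaced endpoints are approximated by disjoint chords of $C_n$ with interlaced endpoints. These must lie on opposite sides of $C_n$.

\begin{lemma}\label{lem:unique}
Two flat charts of the same type, defined on the same domain, differ by a similarity of $\C$.
\end{lemma}
\begin{proof}
After a complex conjugation we may assume that the transition map $f$ is holomorphic. For type II, the transformation rule for Beltrami coefficients shows that $f'/\overline{f'}$ is constant. So $f'$ is constant.

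For type I, suppose that $f'$ is not real at some point. Then two conducting analytic arcs cross transversally there. Take a small circle $c$ around the crossing, and the cycles $C_n$ above. Paths in thin tubes around the two arcs contain crossings of the disk bounded by $C_n$, between interlaced pairs of boundary arcs. By (M2), the two moduli cannot both tend to infinity. So $f'$ is real, and hence constant.
\end{proof}

Now let $M_n$ and $M_n'$ be two coupled sequences of maps, each with a limit, whose sizes have a ratio tending to a positive constant. Suppose that they contain isomorphic pieces, including the triangulations of the faces. The isomorphism may reverse orientation. A domain $V$ of the first limit is \emph{shared} if, for every compact subset of $V$, the faces mapped into it eventually lie in the piece, at rescaled distance from its boundary bounded away from $0$.

\begin{lemma}\label{lem:share}
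Along a subsequence, the isomorphisms converge on $V$ to an injective conformal or anticonformal map $g$ into the second sphere. A curve $\gamma$ in $V$ is conducting if and only if $g(\gamma)$ is. Once Proposition~\ref{prop:qc} is known, we also have $\Bel(\varphi'\circ g)=\Bel(\varphi)$ on $V$.
\end{lemma}
\begin{proof}
Small metric balls away from the boundary of the piece are the same in both maps. So the limit $g$ is injective, maps small balls onto balls, and locally scales distances and masses by constants. Lemma~\ref{lem:rigid} applies. Thin tubes around $\gamma$ and around $g(\gamma)$ consist of the same discrete paths, up to a change of width. This proves the second assertion.

For the third, we show that $\varphi'\circ g\circ\varphi^{-1}$ is conformal or anticonformal. For the uniformization, it is a locally uniform limit of such maps. For the circle packing we use the theorem of He and Schramm \cite{HeS}, which needs no bound on the degrees. It concerns isomorphic packings of triangulated disks in two Jordan domains, whose circles shrink and whose boundary circles approach the two boundaries. It states that any homeomorphism obtained as a locally uniform limit of the induced maps is conformal. Take a small round disk in $V$, and circles $c$ that increase slowly to its boundary. Apply the theorem to the parts of $T_n$ inside the cycles $C_n$, after a reflection if needed.
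\end{proof}

\subsection{Reflecting a ball}
\begin{proof}[Proof of Proposition~\ref{prop:chart}]
Let $A$ be the event that $x$ lies in the domain of a flat chart. Since $x$ has law $\mu$, which has full support, it suffices to show that $\PP(A)=0$. On $A$, fix a flat chart $\psi$ on a Euclidean disk around $x$.

\smallskip\noindent\emph{The reflected map.}
Fix $r>0$. Explore $M_n$ from the root by one phase, until the rescaled depth reaches $r$. Let $\mathfrak e$ be the explored map and $U$ the unexplored map. Let $M_n'$ be obtained by gluing the mirror image of $\mathfrak e$ to $U$, with a uniform offset along the boundary. If the target is swallowed first, put $M_n'=M_n$. By (P1) and \eqref{eq:RN}, the law of $\mathfrak e$ is invariant under reflection. The conditional law of $U$ depends only on the half-perimeter and volume of $\mathfrak e$. So $M_n'$ has the law of $M_n$. Give it its own coupling from Theorem~\ref{thm:GHP} and pass to a joint limit. Primes refer to $M_n'$.

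By \eqref{eq:depth}, the open ball $B=B_D(x,r)$ is shared, through $\mathfrak e$. The domain $O=\Sp\setminus H_r$ is shared, through $U$. In both maps, the rescaled distance from the root to a vertex of $U$ is $r+o(1)$ plus its distance to the boundary. So Lemma~\ref{lem:share} gives conformal or anticonformal bijections
\[
g_1:B\to B',\qquad g_2:O\to O',
\]
and these preserve flatness. In particular $A=A'$.

\smallskip\noindent\emph{Exactly one of $g_1,g_2$ reverses orientation.}
Choose tripods $Y_1\subset B$ and $Y_2\subset O$. Approximate them by discrete tripods in $\mathfrak e$ and in $U$. Let $s_i=\pm1$ record whether the cyclic order of the legs of the $i$th discrete tripod in $M_n$ agrees with that of $Y_i$ in $\Sp$.

Join the ends of $Y_1$ to the ends of $Y_2$ so as to form a theta graph in $\Sp$. Approximating the three new arcs gives a theta graph in $M_n$, with the branch points of the discrete tripods. In any theta graph on a sphere, the cyclic orders at the two branch points are opposite. Hence $s_1=s_2$.

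The same discrete tripods approximate $g_1(Y_1)$ and $g_2(Y_2)$ in $M_n'$, so likewise $s_1'=s_2'$. Only the first discrete tripod has been reflected. This proves the claim.

\smallskip\noindent\emph{The filled ball is symmetric.}
Suppose that $A$ occurs, that $H_r$ lies in the domain of $\psi$, and that $H_r'$ lies in the domain of the corresponding chart $\psi'$. The two limits have the same law, so this event has probability $\PP(A)-o(1)$ as $r\to0$.

By Lemma~\ref{lem:unique}, $\psi'\circ g_1=\sigma_1\circ\psi$ on $B$, for a similarity $\sigma_1$. Taking closures and filling the holes gives $\sigma_1(\psi(H_r))=\psi'(H_r')$.

The domain $O$ is an open topological disk. So it contains an annulus $W$, adjacent to $H_r$, on which both $\psi$ and $\psi'\circ g_2$ are defined. There $\psi'\circ g_2=\sigma_2\circ\psi$, for a similarity $\sigma_2$. The bounded components of the complements of $\psi(W)$ and $\psi'(g_2(W))$ are $\psi(H_r)$ and $\psi'(H_r')$. So $\sigma_2(\psi(H_r))=\psi'(H_r')$ as well.

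Thus $\sigma_2^{-1}\sigma_1$ is an orientation-reversing similarity that preserves the compact set $\psi(H_r)$. It is therefore a reflection in a line. As $r\to0$, the set $H_r$ shrinks to $x$, and on it $\psi$ is a similarity up to an error $o(\diam H_r)$. Hence $\asym(H_r)\to0$ in probability on $A$. By Lemma~\ref{lem:chiral} and Fatou's lemma, $\PP(A)=0$.
\end{proof}

For small $b>0$, a \emph{$b$-chart} is a chart on a spherical disk of radius $b$ that sends the center to $0$ with derivative of modulus $10/b$. By Koebe's theorems, its image contains $2\DD$ and the $b$-charts form a compact family.

\begin{lemma}\label{lem:uniform}
Given $b$ and $\eps$, there is $\eta>0$ such that in every limit, with probability at least $1-\eps$, no $b$-chart is $\eta$-flat over $\DD$.
\end{lemma}
\begin{proof}
Let $\mathcal F_\eta$ be the closure of the set of data for which such a chart exists. For type II, we restrict to data in which $\varphi$ is as in Proposition~\ref{prop:qc}.

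Data in $\bigcap_\eta\mathcal F_\eta$ admit a flat chart, namely a limit of $\eta$-flat $b$-charts with $\eta\to0$, restricted to the preimage of $\DD$. For type I, every recorded tube around the preimage of a horizontal segment has modulus $\infty$ in the approximating data, and hence in their limit. For type II, if $K$-quasiconformal maps converge uniformly and their Beltrami coefficients converge in $L^1$, then the limit map has the limit coefficient \cite[Chapter IV]{LV}.

By Proposition~\ref{prop:chart}, the probability of $\mathcal F_\eta$ decreases to $0$ under every limit law. These probabilities are upper semicontinuous functions on the compact set of limit laws, so the convergence is uniform.
\end{proof}

\subsection{Good collars around every point}\label{sec:collar}
Put $\eps_0=2^{-30}$. Fix $\Lambda,B,\beta$ as in Lemma~\ref{lem:phases} for $\eps=\eps_0$, and put $w=c_{\mathbf q}\beta\Lambda^{-1/4}$. Fix a small $b>0$ such that, with probability at least $1-\eps_0$,
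\begin{equation}\label{eq:b}
\text{every spherical disk of radius $b$ has $D$-diameter less than $w/4$.}
\end{equation}

A \emph{reference copy} of scale $\ell$ has two parts. The first is the map $M_{N(\ell)}$ with its coupling, explored from the root by an $\ell$-approach and, if this succeeds, by an $\ell$-ring. The second is an $\ell$-ring $\mathcal A$ that has exactly its law under $\PP_\infty$. The copy is \emph{faithful} if the approach succeeds and $\mathcal A$ is complete and equal to the ring of $M_{N(\ell)}$. By Lemma~\ref{lem:phases}, we can couple the two parts so that the copy is faithful with probability at least $1-3\eps_0$.

A \emph{test} is an event, determined by a reference copy or by its limit, that fails with probability at most $\eps_0$. In the limit, a copy is \emph{good} if it is faithful, satisfies \eqref{eq:b} and passes the test.

For a good copy, let $r$ be the limiting rescaled depth of the approach, and put $\Sigma=\partial H_{r+w/2}$. This is a connected set that separates $x$ from $\infty$. Its spherical $b$-neighborhood $\Sigma^b$ is the \emph{collar} of the copy. Points of the collar are at distance between $r+w/4$ and $r+3w/4$ from $x$. They can be joined to $\infty$ while staying farther than $r+w/4$ from $x$. By \eqref{eq:depth}, the corresponding faces lie in $\mathcal A$, at rescaled distance at least $w/4-o(1)$ from both of its boundaries.

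\begin{prop}\label{prop:collar}
There is a constant $C$ with the following property. Fix a test, a limit of $M_n$, a compact set $E\subset\C$ and $s>0$. After enlarging the probability space and passing to a subsequence, the following holds with probability at least $1-s$. There are finitely many good reference copies, of sizes less than $n$, whose collars are shared with $M_n$. For every $z\in E$ there is one of them, with sharing map $g:\Sigma^b\to\C$ and an associated number $R\in(0,s)$, such that
\begin{itemize}
\item[(i)] $g(\Sigma)$ separates $z$ from $\infty$;
\item[(ii)] $\dist(z,g(\Sigma))\ge R/C$ and $g(\Sigma^{b/2})\subset B(z,CR)$;
\item[(iii)] $R/C\le|g'|\le CR$ on $\Sigma^{b/2}$.
\end{itemize}
\end{prop}
\begin{proof}
Let $J$ be large and put $\ell_k=\lfloor4^{k-2J}\sqrt n\rfloor$ for $1\le k\le J$. Explore from the root in $J$ stages. Stage $k$ is an $\ell_k$-approach followed, on success, by an $\ell_k$-ring. It ends with half-perimeter at most $2\ell_k+F$. This is at most $3\ell_{k+1}/4$, outside an event whose probability vanishes as $n\to\infty$.

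\smallskip\noindent\emph{One root.}
Under $\PP_\infty$ we can build this exploration from independent reference copies of scales $\ell_1,\dots,\ell_J$. Whenever the $k$th approach succeeds, we use the ring $\mathcal A$ of the $k$th copy. Call stage $k$ good if its approach succeeds and its copy is good.

Given the past, an approach fails with probability at most $\eps_0$. In the limit the copies are independent, and each fails to be good with probability at most $5\eps_0$. If no stage is good, then at least half of the approaches fail or at least half of the copies are not good. This has probability at most
\[
2\cdot2^J(5\eps_0)^{J/2}\le2^{1-12J}.
\]

Under $\PP_n$, run the same exploration and sample the copies from the same conditional law given the exploration. On the event that the final volume is at most $n/2$, the joint law has bounded density with respect to the previous one, by \eqref{eq:RN}. This bound passes to the limit. So the probability that the final volume is at most $n/2$ and no stage is good is $O(2^{-12J})$.

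\smallskip\noindent\emph{Many roots.}
The law of $M_n$ is invariant under uniform re-rooting. Carry out the construction from each of $2^{10J}$ independent uniform oriented edges. In the limit these roots are independent samples from $\mu$. Keep those within Euclidean distance $1$ of $E$.

By \eqref{eq:depth}, all boundaries of an exploration stay within graph distance
\[
\sum_{k\le J}\big((B+\beta)\sqrt{\ell_k}+4F\big)=O(2^{-J}n^{1/4})
\]
of its root. So in the limit each explored region lies in a filled ball of radius $O(2^{-J})$. As $J\to\infty$, these filled balls have uniformly small diameter and mass. In particular the final volumes are at most $n/2$ with high probability. By a union bound, with probability tending to $1$ as $J\to\infty$, every root that we kept has a good stage.

The collar of such a stage is shared with $M_n$. Its image $g(\Sigma^b)$ is at $D$-distance at least $c\,4^{-J}$ from the root, because the ring has depth at least $\beta\sqrt{\ell_1}$. By \eqref{eq:mass}, a ball of radius $c\,4^{-J}/4$ has mass at least $c'2^{-9J}$. So with high probability every $z\in E$ is within distance $c\,4^{-J}/2$ of some root. We assign to $z$ the collar of a good stage of that root.

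\smallskip\noindent\emph{Geometry of the collar.}
Any path of $M_n$ from the root to $v_3$ contains a path that crosses the ring from its inner boundary to its outer boundary. Seen in the reference copy, this crossing starts inside $H_{r+w/2}$ and ends outside it. So it passes within $o(1)$ of $\Sigma$. Hence $g(\Sigma)$ separates the root from $\infty$. A geodesic from the root to $z$ avoids $g(\Sigma^b)$, which proves (i).

Let $R=|g'(y)|$ for a fixed $y\in\Sigma$. Any two points of $\Sigma$ are joined by a chain of $O(b^{-2})$ overlapping disks of radius $b/10$ centered on $\Sigma$. Koebe's distortion theorem along such chains gives (iii), and gives $\diam g(\Sigma^{b/2})=O(R)$. By Koebe's quarter theorem, $g(\Sigma^b)$ contains the $R/C$-neighborhood of $g(\Sigma)$. Since $z\notin g(\Sigma^b)$ and (i) holds, we get (ii). Finally, $R<s$ with high probability when $J$ is large, because the explored regions are small.
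\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:point}]
Take $\eta<1/2$ from Lemma~\ref{lem:uniform} with $\eps=\eps_0$. Let the test be that no $b$-chart of the copy is $\eta$-flat over $\DD$.

Suppose that a $\delta$-flat point exists with positive probability. Then there are a compact set $E$ and $s_0>0$ such that, with positive probability, some $z\in E$ satisfies the flatness condition at all scales below $s_0$. Apply Proposition~\ref{prop:collar} with $s$ small, and consider the collar of $z$.

Fix $y\in\Sigma$. The Euclidean disk with center $g(y)$ and radius $b|g'(y)|/10$ has radius at least $R/C_1$ and lies in $B(z,C_1R)$, for a constant $C_1$. Map this disk onto $\DD$ by a similarity $\sigma$, with the same rotation as in the flatness condition at scale $C_1R$. Then $\sigma$ is $C_2\delta$-flat over $\DD$, for a constant $C_2$. By Lemma~\ref{lem:share}, $\sigma\circ g$ is a $b$-chart of the copy that is $C_2\delta$-flat over $\DD$. For $\delta=\eta/C_2$, this contradicts the test.
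\end{proof}

\subsection{Tightness of the moduli}
Let $X_n$ be the modulus of the paths whose endpoints have images under $\pi_n$ at spherical distance at least $b/4$. It is finite with probability tending to $1$. For $n$ at least some $n_0$, define
\[
a(n)=\inf\{a\ge1:\PP(X_n>a)\le\eps_0\}<\infty,\qquad \bar a(n)=\max_{n_0\le N\le n}a(N).
\]
We write $E^r$ for the Euclidean $r$-neighborhood of $E$, and $|\cdot|$ for Lebesgue measure.

\begin{lemma}\label{lem:metric}
There is a constant $C_0$ such that the following holds for every compact $E\subset\C$ and $r>0$, with probability tending to $1$. There is a metric $\rho$ on $T_n$ with $\area(\rho)\le C_0\,\bar a(n)|E^r|$ such that every path $\gamma$ from $u$ to $v$ with $\pi_n(\gamma)\subset E$ satisfies
\[
\len_\rho(\gamma)\ge|\pi_n(u)-\pi_n(v)|-r .
\]
\end{lemma}
\begin{proof}
It suffices to argue along subsequences. Apply Proposition~\ref{prop:collar} with the test $\{X_N\le a(N)\}$ and with an arbitrarily small $s<r/(3C)$. By the Vitali covering lemma, there are finitely many points $y_j\in E$, with associated numbers $R_j$, such that the disks $B(y_j,R_j/(10C))$ are disjoint and the disks $B(y_j,R_j/(2C))$ cover $E$. So $\sum_jR_j^2=O(|E^r|)$.

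The copy assigned to $y_j$ has a metric of area at most $2\bar a(n)$ that gives length at least $1$ to every path with spherical displacement at least $b/4$. Restrict it to the ring and transfer it to $T_n$. Call the result $\rho_j$, and put $\rho=\max_j3CR_j\rho_j$. This metric has the required area.

Consider a path whose image starts in $B(y_j,R_j/(2C))$ and leaves $B(y_j,2CR_j)$. It passes within $o(1)$ of $g(\Sigma)$ and afterwards leaves $g(\Sigma^{b/2})$. So for large $n$ it gains $\rho$-length at least $3CR_j$ before the exit, while its displacement is at most $3CR_j$. Cut $\gamma$ successively into such pieces. The last, unfinished piece has displacement less than $r$.
\end{proof}

The three marked vertices play symmetric roles. So Lemma~\ref{lem:metric} also holds in the coordinates that send $0$ or $1$ to $\infty$. By passing to a subsequence, we may assume in any limit that its conclusion holds for all large $n$, simultaneously for all rational $r$ and all finite unions $E$ of rational closed disks.

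\begin{prop}\label{prop:tight}
The sequence $a(n)$ is bounded.
\end{prop}
\begin{proof}
Suppose not. Choose a subsequence along which $a(n)=\bar a(n)\to\infty$, and take a limit. With probability at least $\eps_0$ we have $X_n\ge a(n)$ for all large $n$. We show that on this event there is a $\delta$-flat point of type I for every $\delta$. This contradicts Proposition~\ref{prop:point}.

By subadditivity, along a further subsequence there are a rational closed disk $E_0$, in one of the three coordinates, and a constant $c>0$ with the following property. The paths with image in $E_0$ and displacement at least $c$ have modulus at least $c\,a(n)$. Let $\nu_n$ be the measure given by (M1) for this family. For the metrics of Lemma~\ref{lem:metric},
\begin{equation}\label{eq:dual}
\int\len_\rho\,d\nu_n\le C'|E^r|^{1/2}.
\end{equation}

First take $E=E_0$. Then \eqref{eq:dual} bounds the mean of the maximal number of disjoint subpaths with displacement $2r$ by $O(1/r)$. So the images of the $\nu_n$ under $\pi_n$ are tight in the space of curves. Let $\nu$ be a subsequential limit. A tube around a curve in the support of $\nu$ has $\nu_n$-mass bounded below. By (M1) its modulus tends to infinity. So $\nu$-almost every curve is conducting.

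Next take a general $E$. The length of a curve in the interior of $E$ is the supremum of the total displacement of finitely many disjoint subcurves lying there. Let $n\to\infty$ and then $r\to0$ in \eqref{eq:dual}. By Fatou's lemma, the $\nu$-mean of this length is at most $C'|E|^{1/2}$. So $\nu$-almost every curve is rectifiable, and the mean arclength measure is non-zero and absolutely continuous with respect to Lebesgue measure. A rectifiable curve, parametrized by arclength, has a unit derivative almost everywhere. Hence the points at which some conducting curve has a unit derivative form a set of positive outer measure.

Fix $\delta>0$. By countable subadditivity, there are a direction $\theta$, a number $s_0>0$ and a set $Y\subset\C$ of positive outer measure with the following property. For $y\in Y$ and $s\le s_0$, the segment with center $y$, direction $\theta$ and length $2s$ is within $\delta s/2$ of a conducting curve. Let $z$ be a density point of $Y$. For small $s$, every point of $B(z,s)$ is within $\delta s/2$ of $Y$. So every segment of direction $\theta$ in $B(z,s)$ is within $\delta s$ of a conducting curve. This says that $z$ is $\delta$-flat.
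\end{proof}

\subsection{Proof of Proposition~\ref{prop:qc}}
Consider a limit. In this section all disks and distances are spherical. By Lemma~\ref{lem:metric} and Proposition~\ref{prop:tight}, there are constants $C_3$ and $s_1$ such that, almost surely, for all $z$ and all $s\le s_1$,
\begin{equation}\label{eq:annulus}
\limsup_{n}\ \Mod\{\text{paths whose image under $\pi_n$ joins }B(z,1.1s)\text{ to }\Sp\setminus B(z,1.4s)\}\le C_3 .
\end{equation}
We take $s_1$ so small that a disk of radius $4s_1$ contains at most one of $0,1,\infty$. The preimage under $\pi_n$ of a disk, or of the complement of a disk, lies in a connected union of faces whose image is only $o(1)$ larger. So we can apply (M3) to such preimages.

\smallskip\noindent\emph{Continuity.}
Average the metrics of $k$ disjoint annuli in \eqref{eq:annulus}. This shows that the paths from $B(z,2^{-k}s_1)$ to $\Sp\setminus B(z,s_1)$ have modulus at most $C_3/k+o(1)$. The second set contains two of the marked points, so its embedded image has diameter bounded below. By (M3), the embedded image of the first set has small diameter when $k$ is large, uniformly in $z$. Hence the set of pairs $(\pi_n,z_n)$ converges to the graph of a continuous map $\varphi$ that fixes $0,1,\infty$. The largest embedded triangle or circle shrinks to a point.

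\smallskip\noindent\emph{Injectivity and distortion.}
We may now use the logarithmic bound in (M3). Together with \eqref{eq:annulus}, it gives
\begin{equation}\label{eq:yolk}
\diam\varphi(B(z,s))\le C_4\dist\big(\varphi(B(z,s)),\ \varphi(\Sp\setminus B(z,3s/2))\big).
\end{equation}
If $z'$ is at distance $s$ from $z$, then $B(z',s)$ meets both $B(z,s)$ and the complement of $B(z,3s/2)$. Therefore
\begin{equation}\label{eq:chain}
\diam\varphi(B(z,s))\le C_4\diam\varphi(B(z',s)).
\end{equation}
Suppose $\varphi(y)=\varphi(z)$ with $y\ne z$. By \eqref{eq:yolk}, $\varphi$ is constant on a small disk around $z$. By \eqref{eq:chain} it is then constant on $\Sp$, which is false. So $\varphi$ is injective, and hence a homeomorphism of $\Sp$.

Finally, cover $B(z,2s)$ by a bounded number of disks of radius $s$. Applying \eqref{eq:chain} along chains of bounded length, and then \eqref{eq:yolk}, gives
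\[
\diam\varphi(B(z,2s))\le C_5\diam\varphi(B(z,s))\le C_4C_5\min_{y\in\partial B(z,2s)}\dist(\varphi(y),\varphi(z)).
\]
This is the metric definition of quasiconformality, with a deterministic constant that does not depend on the limit. \qed

\end{document}
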